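\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\title{A phase transition for hard convex polygons in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that random non-overlapping placements of a single convex figure in the Euclidean plane can undergo a phase transition. If $n\ge 9$ is divisible by $3$, then the gas of translates of a regular $n$-gon has several Gibbs measures at every sufficiently large activity, and each ergodic one breaks the rotational symmetry of the polygon. No lattice structure is imposed, and vacancies and dislocations are allowed. The proof combines the Brunn--Minkowski inequality with a Peierls argument in which independent samples are sewn together.
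\end{abstract}
\maketitle

\section{Introduction}

A placement of a plane figure $S$ is a collection of translates of $S$ with disjoint interiors. Giving weight $z^N$ to each placement of $N$ copies in a region $A$ leads to the generating function
\begin{equation}\label{Z}
Z_A(z)=\sum_{N\ge0}\frac{z^N}{N!}\,
\mathrm{vol}\{(x_1,\dots,x_N)\in A^N:\text{ the }x_i+S\text{ do not overlap}\}.
\end{equation}

Schneider \cite{Sch} showed that on large tori the coefficients of this series form a polynomial sequence of binomial type in the area, as do their analogues for polyominoes. Formally, then, $Z_A=e^{P(z)|A|}$ for a single series $P$. This is the Mayer series of statistical mechanics. For small $z$ it converges, and there is only one way to choose a random placement in the whole plane, that is, only one Gibbs measure \cite{Ru69}; see \cite{GJ} for recent progress. The central question about these models, at least since the simulations of Alder and Wainwright \cite{AW}, has been whether the non-overlap condition alone can destroy this uniqueness when $z$ is large. We show that it can.

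\begin{theorem}\label{main}
Let $S$ be a regular $n$-gon, where $n\ge9$ is divisible by $3$. Put $k=n/6$ if $n$ is even and $k=n/3$ if $n$ is odd. For all sufficiently large $z$, the gas of translates of $S$ has at least $k\ge2$ ergodic Gibbs measures, and no ergodic Gibbs measure is invariant under rotation by $2\pi/n$.
\end{theorem}

For example, translates of a regular dodecagon can be packed along either of two triangular lattices, which differ by a rotation of $30^\circ$. At high activity a random placement selects one of the two orientations and keeps it throughout the plane. Only the orientation is ordered: translation symmetry is not broken in two dimensions \cite{Ri}.

To our knowledge, non-uniqueness was not known for identical hard convex particles in any Euclidean space. Bowen, Michelen and Perkins \cite{BMP} recently proved a phase transition for discs in the hyperbolic plane. The Euclidean results we know use several species or orientations of particles \cite{Ru71,DGJ} or attractive forces \cite{LMP,OAI}. Bowen, Lyons, Radin and Winkler \cite{BLRW} showed that certain non-convex interlocking particles link into an infinite cluster at high density. Orientational order has been proved for particles that are required to retain a lattice structure \cite{MR,Ga}. For figures confined to a lattice there is a general theory \cite{JL,He}, but it rests on expansions that are not available for a vibrating crystal. Our theorem does not cover discs, and it does not assert that $P(z)$ has a singularity.

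The symmetry relating our phases moves space, so we cannot remove a boundary between phases by flipping its interior, as in the Peierls argument. Instead we take many independent samples, keep from each the region occupied by one phase, and cover the plane with these regions. The entropy of such a patchwork is controlled as in Shearer's lemma \cite{CGFS}. Most of the work goes into showing that its seams cost much less than the boundaries we discarded.

Section \ref{defs} fixes terminology and states a precise form of Theorem \ref{main}. Section \ref{limit} studies the polytopes that describe small vibrations of a perfect packing. In Section \ref{free} we show that any placement of nearly optimal free energy is close to a specific lattice. Section \ref{seams} constructs the seams, and Section \ref{patch} completes the proof. Section \ref{gen} discusses other figures.

\section{Background and Definitions}\label{defs}

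We identify the plane with $\CC$. After scaling, $K=S-S$ is a regular $6k$-gon of inradius $1$. We call the outer unit normals of its sides simply \textit{normals}. They fall into $k$ sets of six, which generate triangular lattices $\LL_0,\dots,\LL_{k-1}$ of covolume $v=\sqrt3/2$. We rotate $K$ so that neither coordinate axis contains a nonzero vector of any $\LL_j$. All squares are parallel to the axes. For a square $Q$ we write $\ell(Q)$ for its side, $tQ$ for the concentric square of side $t\ell(Q)$, and $Q^\circ$ for $Q$ with a margin of width $20$ removed.

\begin{definition}
A \textit{packing} is a set $X\subset\CC$ of \textit{particles} such that any distinct $x,y\in X$ satisfy $\langle\nu,y-x\rangle\ge1$ for some normal $\nu$. We put $X_A=X\cap A$ and $N(A)=|X_A|$. A \textit{Gibbs measure} is the law of a random packing such that, for bounded $A$ and given $X\setminus A$, the set $X_A$ is a Poisson process of intensity $z$ conditioned on $X$ being a packing.
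\end{definition}

The words stationary and ergodic refer to all translations of the plane. Ergodic Gibbs measures exist for every $z$ \cite{Pr}. The \textit{pressure} $P=\lim |Q|^{-1}\log Z_Q(z)$, taken over growing squares, exists by subadditivity and tends to infinity with $z$. Our large parameter is
\[
\la=2vP/3.
\]
Unless we say otherwise, $o(\cdot)$ refers to $z\to\infty$ and is uniform over random packings. We fix a sufficiently small $\eps=\eps(k)>0$. Positive constants $c,C$ may depend on $K$ and $\eps$, except that constants multiplying a power of $\eps$ are absolute.

\begin{definition}
A \textit{bond} is a pair $e=(x,y)$ of particles with $|y-x|\le1+\eps$. The vector $y-x$ is then within $2\sqrt\eps$ of a unique normal $\nu$, and the \textit{gap} of $e$ is $g_e=\langle\nu,y-x\rangle-1\in[0,\eps]$. A closed triangle is \textit{tight} if its sides are bonds, and these sides are called \textit{edges}. A \textit{flaw} is a point of the plane lying in no tight triangle.
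\end{definition}

Tight triangles meet only in common vertices or sides. The three normals around a tight triangle sum to zero and lie in one lattice $\LL_j$; we call $j$ its \textit{type}. The type is constant on connected open sets without flaws. Let $\cT(Q)$ be the set of tight triangles meeting $Q^\circ$, and let $f(A)$ be the area of the part of $A$ within distance $1$ of a flaw. The flaws in a large square $A$ can be covered by $Cf(A)$ discs of radius $2$.

A tight triangle $\Delta$ of type $j$ is a translate of the image of a face of $\LL_j$ under a map $p\mapsto(1+\alpha)p+\beta\bar p$, with $\alpha=\alpha_\Delta$ and $\beta=\beta_\Delta$ small. The side with normal $\nu$ has gap $\mathrm{Re}(\alpha+\beta\bar\nu/\nu)$. Hence $\mathrm{Re}\,\alpha$ is the mean of the three gaps, and for every real $t$,
\begin{equation}\label{tri}
|\Delta|-\frac v2=\frac v3\sum_{e\in\Delta}g_e+\frac v2\bigl(|\alpha|^2-|\beta|^2\bigr),
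\qquad
|\mathrm{Re}\,\alpha-t|+|\beta|\le\sum_{e\in\Delta}|g_e-t|.
\end{equation}

We next describe where a packing wastes area, following the classical proof of Thue's theorem on disc packings \cite{FT}. Draw an open disc of radius $1/\sqrt3$ about each particle, and let $2\kappa(d)$ be the area common to two such discs at distance $d$. The \textit{energy} $\cE$ is Lebesgue measure on the uncovered set together with an atom of mass
\[
6\kappa(1)-\sum_{y\ne x}\kappa(|x-y|)
\]
at each particle $x$.

\begin{lemma}\label{energy}
The measure $\cE$ is nonnegative, and every large square $Q$ satisfies
\[
\cE(Q)=|Q|-vN(Q)+O(\ell(Q)),\qquad
\cE(Q)\ge\sum_{\Delta\in\cT(Q)}\Bigl(|\Delta|-\frac v2\Bigr)+cf(Q^\circ).
\]
If there is no flaw within distance $5$ of $A$, then $\cE(A)$ is at most the sum of $|\Delta|-v/2$ over tight triangles within distance $2$ of $A$.
\end{lemma}
\begin{proof}
Particles are at least $1$ apart, so no point lies in three discs. Since $6\kappa(1)=\pi/3-v$, inclusion-exclusion gives the first formula. Applied inside a tight triangle, it shows that $|\Delta|-v/2$ is the uncovered area of $\Delta$ plus the sum of $\kappa(1)-\kappa(d)$ over its side lengths $d$.

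Two particles within $2/\sqrt3$ of $x$ subtend an angle greater than $51.3^\circ$ at $x$, and greater than $52.5^\circ$ if one of them is within $1.1$. So there are at most seven such particles. If there are seven, none is within $1.1$, and the atom at $x$ is at least $6\kappa(1)-7\kappa(1.1)>0.1$. In all cases, the atom is at least the sum of $\kappa(1)-\kappa(d)$ over the bonds at $x$. Equality holds if $x$ has six bonds, and otherwise the difference is at least $\kappa(1)-\kappa(1+\eps)$.

Each bond has two endpoints and lies in at most two tight triangles. Moreover, if $x$ and the particles bonded to it all have six bonds, then $x$ is surrounded by tight triangles. Thus every flaw is either more than $3$ away from all particles or within $10$ of a particle with fewer than six bonds. The remaining claims follow.
\end{proof}

We will prove the following statement. It implies Theorem \ref{main}, because the rotations of $K$ preserve the set of ergodic Gibbs measures and permute the types cyclically.

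\begin{theorem}\label{precise}
For every $\eta>0$ and all sufficiently large $z$, each ergodic Gibbs measure has a type $j$ such that the origin lies in a tight triangle of type $j$ with probability at least $1-\eta$.
\end{theorem}

\section{The Close-Packing Limit}\label{limit}

At high pressure the gaps have order $1/\la$, and on this scale the admissible displacements form a polytope, as observed by Salsburg and Wood \cite{SW}. In this section we study the volumes of these polytopes.

Let $\LL=\LL_0$, with unit vectors $e_1+e_2+e_3=0$. We transport all notation to the other $\LL_j$ by rotation. A \textit{link} of direction $i$ is a pair $e=(p,p+e_i)$ of sites. For $\varphi:\LL\to\CC$ put $\nabla_e\varphi=\varphi(p+e_i)-\varphi(p)$ and $D_e\varphi=\langle e_i,\nabla_e\varphi\rangle$. A \textit{rhombus} of side $m$ is a translate of $\{ie_1+je_2:0\le i,j<m\}$. Let $B_m=\{ie_1+je_2:0<i,j<m\}$, and let $E_m$ be the set of links meeting $B_m$. For $h\in[0,\infty)^{E_m}$ define
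\[
\Pi_m(h)=\{\varphi:\ \varphi=0\text{ off }B_m,\ \ h_e+D_e\varphi\ge0\text{ for }e\in E_m\},
\]
and let $V_m(h)$ be its volume. We write $|h|$ for the $\ell^1$ norm, and we identify $a\in(0,\infty)^3$ with the vector equal to $a_i$ on links of direction $i$.

The sum of $D_e\varphi$ along a lattice line vanishes. So the numbers $h_e+D_e\varphi$ on each line range over a subset of a simplex, and those in two directions determine $\varphi$. It follows that $|\varphi(p)|\le C|h|$ on $\Pi_m(h)$, and that $V_m(a)\le(Ca_ia_j)^{|B_m|}$ for $i\ne j$.

We will use the following \textit{filling construction} several times. Tile most of a large region by rhombi of side $m$, choose $\varphi$ from $\Pi_m(a)$ in each copy of $B_m$, and let $|\varphi(p)|\le\delta$ at all other sites. The result is bounded and satisfies the constraints for $a+2\delta$. As $V_m$ is monotone and homogeneous, this shows that
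\[
s(a)=\lim_{m\to\infty}m^{-2}\log V_m(a)
\]
exists and is unchanged if the rhombi are rotated by $120^\circ$. Thus $s$ is cyclically symmetric, and $s(ta)=s(a)+2\log t$. By the Brunn--Minkowski inequality $\log V_m$ is concave, so $s$ is concave and the convergence is locally uniform.

Put $\Phi(a)=s(a)-|a|$. Our upper bound on $V_m$ shows that $\Phi$ attains a maximum $\Phi^*$, and by scaling every maximizer has $|a|=2$.

\begin{theorem}\label{smooth}
The only maximizer of $\Phi$ is $a^*=(\frac23,\frac23,\frac23)$, and $\Phi(a)=\Phi^*-o(|a-a^*|)$ as $a\to a^*$.
\end{theorem}

\subsection{Arbitrary regions}

Let $R\ge2$, and let $W_1,W_2,W_3:\CC\to[0,1]$ be log-concave, with $W_i\ge e^{-6}$ on the unit disc about $2e_i$. For finite $\Lambda\subset\LL$ let $\partial\Lambda$ be the set of links with one end in $\Lambda$, and put
\begin{equation}\label{Psi}
\Psi(\Lambda)=\sup_h\ \log\int_{|\varphi(p)|\le R}\ \prod_{e\subset\Lambda}W_{i(e)}(h_e+\nabla_e\varphi)\prod_{p\in\Lambda}d\varphi(p),
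\end{equation}
where $i(e)$ is the direction of $e$ and the $h_e$ range over $\CC$.

\begin{lemma}\label{shape}
There is a number $\psi$ with the following properties.
\begin{enumerate}
\item[(a)] $\bigl|\Psi(\Lambda)-\psi|\Lambda|\bigr|\le C|\partial\Lambda|\log R\,\log(2|\Lambda|)$ for every nonempty $\Lambda$.
\item[(b)] If $t$ factors are omitted in \eqref{Psi}, the integral is at most $R^{Ct}e^{\Psi(\Lambda)}$.
\item[(c)] On the torus $\LL/n\LL$, the supremum of the integral over vectors $h$ depending only on direction is $e^{\psi n^2+O(n\log R)}$.
\item[(d)] If $\pi\in[\frac12,2]^3$ and $W_i(u)\le e^{-\pi_i\langle e_i,u\rangle}\mathbf 1_{\langle e_i,u\rangle\ge0}$, then $\psi\le\sup_a(s(a)-\pi\cdot a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The average of one factor over $|h_e|\le4R$ is at least $c/R^2$, whatever $\varphi$ is. This proves (b). It also shows that for disjoint $\Lambda,\Lambda'$ joined by $t$ links,
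\[
0\le\Psi(\Lambda)+\Psi(\Lambda')-\Psi(\Lambda\cup\Lambda')\le Ct\log R.
\]
Hence $\Psi$ equals $\psi n^2+O(n\log R)$ on rhombi of side $n$, for some $\psi$. Adding or removing such a rhombus changes $\Psi(\Lambda)-\psi|\Lambda|$ by $O(n\log R)$.

Let $\Lambda_i$ be the union of the dyadic rhombi of side $2^i$ having more than half their sites in $\Lambda$. If such a rhombus and its parent are classified differently, then $\Lambda$ fills between $1/8$ and $7/8$ of the parent, which therefore contains at least $c2^i$ links of $\partial\Lambda$. So $\Lambda_i$ and $\Lambda_{i+1}$ differ in at most $C2^{-i}|\partial\Lambda|$ rhombi of side $2^i$. Since $\Lambda_0=\Lambda$, and $\Lambda_i$ is empty once $4^i\ge2|\Lambda|$, we obtain (a).

By the averaging used for (b), closing a rhombus into a torus changes the logarithm of the supremum by $O(n\log R)$. On the torus the integral is log-concave in $h$, by Pr\'ekopa's theorem \cite{Pk}, so averaging $h$ over translations cannot decrease it. This proves (c).

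For (d), put $a_i=\langle e_i,h_e\rangle$. The torus integral is at most $e^{-n^2\pi\cdot a}$ times the volume of the set where $|\varphi|\le R$ and $a_{i(e)}+D_e\varphi\ge0$. This set is empty unless $a\ge0$. Regard $\varphi$ as a function on $B_{n+1}$, and multiply it by $\min\{1,\delta\,\mathrm{dist}(p,B_{n+1}^c)/R\}$. The product lies in $\Pi_{n+1}(a+\delta)$, and the Jacobian is $e^{-O(n)}$ for fixed $R$ and $\delta$. Now let $n\to\infty$ and then $\delta\to0$.
\end{proof}

Let $\Phi_\la$ be the value of $\psi$ for $R=\la^4$ and the weights
\begin{equation}\label{W}
W_i(u)=e^{-\langle e_i,u\rangle}\,\mathbf 1\{\langle e_i,u\rangle\ge0,\ |u|\le2\sqrt\eps\la\},
\end{equation}
and define $\gamma$ by $z=\la^2\exp(vP-\Phi_\la+\gamma)$.

\begin{lemma}\label{gamma}
We have $\Phi_\la\to\Phi^*$ and $\gamma\le(\frac23+o(1))/\la$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{shape}(d) and the filling construction. In part (c) we may also average over the rotations and reflections permuting the $e_i$, and so take $h_e=te_{i(e)}$ with $t$ real. Let $t$ converge along a subsequence as $n\to\infty$. The proof of (d) gives $\Phi_\la\le\Phi(t,t,t)=s(1,1,1)+2\log t-3t$, so $t=\frac23+o(1)$.

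For $\varphi$ in the support of the integrand, place particles at $(1+t/\la)p+\varphi(p)/\la$, with $p$ in a rhombus of side $n$. Linked sites do not conflict. Other pairs are at least $\sqrt3(1-C\sqrt\eps)>3/2$ apart, so we have a packing, and it determines $\varphi$. It lies in a parallelogram of area $n^2v(1+t/\la)^2+O(n)$. Letting $n\to\infty$ gives
\[
\log z-2\log\la+\Phi_\la+3t\le vP(1+t/\la)^2=vP+3t+\frac{3t^2}{2\la}.\qedhere
\]
\end{proof}

\subsection{Uniqueness and differentiability}

\begin{proof}[\textbf{Proof of Theorem~\ref{smooth}}]
In this proof $o(m^2)$ refers to $m\to\infty$. The numbers $h_e+D_e\varphi$ sum to $|h|$ on $\Pi_m(h)$. So Lemma \ref{shape}(a),(d) with $R=C(1+|h|)$ gives
\begin{equation}\label{wulff}
\log V_m(h)\le m^2\Phi^*+|h|+Cm\log m\,\log(2+|h|).
\end{equation}

Let $a$ be a maximizer, fix $m\ge3$, and let $\varphi$ be uniform in $\Pi_{lm}(a)$. The set $B_{lm}$ contains $l^2$ copies of $B_m$. Let $\xi$ be the restriction of $\varphi$ to the remaining sites, and let $g=(a_{i(e)}+D_e\varphi)_{e\in E_m}$ be read in a uniformly chosen copy. Given $\xi$, the copies are independent and uniform in translates of the corresponding polytopes $\Pi_m(g)$. Writing $\mathsf h$ for differential entropy, we have
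\begin{equation}\label{skel}
\log V_{lm}(a)=\mathsf h(\xi)+l^2\,\E\log V_m(g).
\end{equation}
The vector $\xi$ is determined by the sums of $a_{i(e)}+D_e\varphi$ between consecutive remaining sites on lines of directions $1$ and $2$. These are of order $l^2m$ nonnegative numbers with total $O(l^2m^2)$, so $\mathsf h(\xi)\le Cl^2m\log m$. Also $\E\sum_{i(e)=i}g_e\le a_im^2$. Thus $g$ converges in law along a subsequence as $l\to\infty$. The positive part of $\log V_m(g)$ is uniformly integrable, so the limit satisfies
\begin{equation}\label{lim}
\E\sum_{i(e)=i}g_e\le a_im^2,\qquad \E\log V_m(g)=m^2(\Phi^*+2)+o(m^2),
\end{equation}
the upper bound coming from \eqref{wulff}. In particular $V_m(g)>0$ almost surely.

Let $a'$ be another maximizer, with corresponding $\xi'$ and $g'$. By McCann's displacement convexity \cite{Mc}, some coupling satisfies $\mathsf h(\frac{\xi+\xi'}2)\ge\frac12\mathsf h(\xi)+\frac12\mathsf h(\xi')$. Filling in the copies uniformly and using \eqref{skel}, we get
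\[
\log\frac{V_{lm}(\frac{a+a'}2)}{\sqrt{V_{lm}(a)V_{lm}(a')}}\ \ge\ l^2\,\E\log\frac{V_m(\frac{g+g'}2)}{\sqrt{V_m(g)V_m(g')}}.
\]
The left side divided by $l^2$ tends to zero, and the integrand on the right is nonnegative. It therefore vanishes under a joint limit law. By the equality case of the Brunn--Minkowski inequality \cite{RS}, $\Pi_m(g)$ and $\Pi_m(g')$ are almost surely translates.

Let $\varphi_0$ be the centroid of $\Pi_m(g)$, and put $h_e=D_e\varphi_0-\min_{\Pi_m(g)}D_e$. Then $\Pi_m(h)=\Pi_m(g)-\varphi_0$, and in each direction the sum of the $h_e$ is at most that of the $g_e$. The same vector $h$ is obtained from $g'$. By \eqref{wulff} and \eqref{lim},
\[
2m^2-o(m^2)\le\E|h|\le m^2\sum_i\min\{a_i,a_i'\}.
\]
Since $|a|=|a'|=2$, this forces $a=a'$. Symmetry then gives $a=a^*$.

It remains to show that $s$ is differentiable at $a^*$. For $d\in[0,\infty)^3$, relaxing the constraints only inside the copies of $B_m$ and applying Jensen's inequality gives, in the limit,
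\[
s(a^*+d)-s(a^*)\ge m^{-2}\,\E\bigl[\log V_m(g+d)-\log V_m(g)\bigr].
\]
The half-spaces defining $\Pi_m$ have distinct normals, so the directional derivative of $V_m$ is linear in the direction wherever $V_m>0$ \cite{RS}. By Fatou's lemma, the right partial derivatives of $s$ satisfy
\[
\sum_ia_i^*\,\partial_i^+s(a^*)\ge m^{-2}\,\E\,\frac{d}{dt}\Big|_{t=0}\log V_m(g+ta^*).
\]
Now $\Pi_m(g+ta^*)\supset\Pi_m(g)+t\Pi_m(a^*)$. By Brunn--Minkowski in dimension $N=2|B_m|$, the last derivative is at least
\[
N\bigl(V_m(a^*)/V_m(g)\bigr)^{1/N}\ge N+\log V_m(a^*)-\log V_m(g).
\]
Using \eqref{lim} and letting $m\to\infty$, we find $\sum_ia_i^*\partial_i^+s(a^*)\ge2$. Every supergradient $\pi$ of $s$ at $a^*$ has $\pi_i\ge\partial_i^+s(a^*)$, and $\pi\cdot a^*=2$ by scaling. So the supergradient is unique, and the concave function $s$ is differentiable at $a^*$.
\end{proof}

\section{Free Energy}\label{free}

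In this section we estimate the free energy of an arbitrary random packing with error $o(1/\la)$ per unit area. This precision is needed because turning a crystal through an angle $1/\la$ costs only about $1/\la$ per unit area, while such a mismatch would already spoil our seams.

Let $\mathfrak m_A$ be the measure $\sum_N(\la^2e^{-\Phi_\la})^N dx_1\cdots dx_N/N!$ on finite subsets of $A$. If $X_A$ has density $\rho$ with respect to $\mathfrak m_A$, its \textit{entropy} is $H(X_A)=-\E\log\rho(X_A)$; otherwise it is $-\infty$. Entropy obeys the chain rule. Conditioning lowers it, and conditioning on a discrete variable lowers it by at most the Shannon entropy of that variable. For any function $U$ of $X_A$, Jensen's inequality gives
\begin{equation}\label{jensen}
H(X_A)\le\E U+\log\int_{\text{packings}}e^{-U}\,d\mathfrak m_A.
\end{equation}

\begin{definition}
The \textit{free energy} of a random packing in $A$ is
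\[
F(A)=\E[P\cE(A)-\gamma N(A)]-H(X_A).
\]
\end{definition}

Note that $F(A\cup B)\ge F(A)+F(B)$ for disjoint $A$ and $B$.

\begin{lemma}\label{var}
Fix $z$. As the square $T$ grows, $F(T)\ge-o(|T|)$ uniformly over random packings. For a stationary Gibbs measure, $F(Q)\le0$ for every square $Q$.
\end{lemma}
\begin{proof}
Let $H_z$ be the entropy with $z$ in place of $\la^2e^{-\Phi_\la}$. By Lemma \ref{energy}, $F(T)=P|T|-H_z(X_T)+O(P\ell(T))$. Always $H_z(X_T)\le\log Z_T$. For a Gibbs measure, conditioning on $X\setminus T$ gives $H_z(X_T)\ge\log Z_{T^\circ}$, so $F(T)\le o(|T|)$. Now tile $T$ by translates of $Q$.
\end{proof}

We use the scales
\[
b=\la^{1/100},\qquad w=\lfloor b^5\rfloor,\qquad r=b^{10}.
\]
An edge is \textit{long} if $\la g_e>b$, and \textit{short} otherwise.

In a convex region with no flaw within distance $3$, summing normals along paths of edges assigns to each particle $x$ a \textit{label} $\sigma(x)\in\LL_j$, well defined up to a common translation. Two particles $x,y$ are joined by a path of at most $C|x-y|$ edges, so
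\begin{equation}\label{bilip}
|\sigma(x)-\sigma(y)-(x-y)|\le C\sqrt\eps\,|x-y|.
\end{equation}
In particular labels are distinct.

\begin{definition}
If there is no flaw within $5w$ of the particle $x$, its \textit{window} consists of the particles labelled by the rhombus of side $2w+1$ centered at $\sigma(x)$, and $\hat x$ is their mean position. If there is also no long edge within $5w$, then $x$ is \textit{clean}. Move each clean particle $x$ to $\hat x$, and let $\hat\alpha_\Delta,\hat\beta_\Delta$ be the resulting parameters of a tight triangle $\Delta$. With $\alpha_0=2/(3\la)$, the \textit{disorder} in $A$ is
\[
\cD(A)=f(A)+\sum_{\Delta\cap A\ne\emptyset}Y_\Delta,\qquad Y_\Delta=|\hat\alpha_\Delta-\alpha_0|^2+|\hat\beta_\Delta|^2.
\]
\end{definition}

\begin{theorem}\label{fe}
We have $\gamma=o(1)$. For every random packing, $F(Q)\ge-o(|Q|)$ if $\ell(Q)\ge\la$, and
\[
F(Q)\ge\min\bigl\{|Q|/\la,\ c\la\,\E\cD(\tfrac12Q)\bigr\}-o(|Q|/\la)\qquad\text{if }\ell(Q)\ge\la^2.
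\]
\end{theorem}

Let $G(Q)$ and $G'(Q)$ be the sums of $\la g_e$ over the short and the long edges, respectively, of triangles in $\cT(Q)$. Put $I(Q)=G'(Q)+\la f(Q^\circ)$. These quantities depend only on $X_Q$, and when $Q$ is cut into smaller squares, the sum of their values is at most the value on $Q$.

\subsection{Charts}

Labels may fail to be consistent around a flaw, and then we say that there is a dislocation. We show that a dislocation forces $I$ to be large.

\begin{lemma}\label{second}
Away from flaws, regard position as a function of the label. Each of its second differences is a fixed linear combination of nearby first differences of gaps. In particular $|\hat x-x|\le Cb^{11}/\la$ for clean $x$.
\end{lemma}
\begin{proof}
Let $u$ be position minus label, let $u_i=\langle e_i,u\rangle$, let $\tau_i$ be the shift by $e_i$, and let $\nabla_i=\tau_i-1$. The gaps are $g_i=\nabla_iu_i$, and $u_1+u_2+u_3=0$. Hence $\nabla_i\nabla_3u_3=\nabla_ig_3$ and $\nabla_1\nabla_2u_3=-\nabla_2g_1-\nabla_1g_2$. The identity $\nabla_1+\tau_1\nabla_2+\tau_1\tau_2\nabla_3=0$ then handles $\nabla_1^2u_3$ and $\nabla_2^2u_3$. The same applies to $u_1$ and $u_2$. Since the window is symmetric, $|\hat x-x|\le Cw^2b/\la$ for clean $x$.
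\end{proof}

\begin{definition}
A \textit{chart} in $Q$ is a set of particles, at distance at least $30$ from the complement of $Q$, labelled bijectively by a set $\Lambda$ in some $\LL_j$ so that each link in $\Lambda$ is an edge with the corresponding normal. An \textit{atlas} is a family of disjoint charts. Its \textit{cost} is the sum of $|\partial\Lambda|$ over the charts, plus the number of long edges in charts, plus the number of particles of $Q$ in no chart.
\end{definition}

\begin{lemma}\label{atlas}
If $\la\le\ell(Q)\le\la b$, every packing has an atlas in $Q$ of cost at most $C\ell(Q)+CI(Q)/b$.
\end{lemma}
\begin{proof}
Write $\ell=\ell(Q)$ and $I=I(Q)$, and discard the margin of width $30$. There are at most $I/b$ long edges, and the flaws in $Q^\circ$ are covered by $CI/\la$ discs of radius $2$. A rectangle with no flaw within distance $3$ gives a chart whose boundary is bounded by a multiple of its perimeter.

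Suppose first that $I\ge\la b^4$. Cut the region into squares of side about $\la/b$. Repeatedly quarter those within distance $3$ of a flaw, until the sides are about $1$. The total perimeter is at most $C\ell^2b/\la+C(I/\la)(\la/b)\le CI/b$, and at most $CI/\la$ particles are left over.

Now suppose that $I<\la b^4$. For a particle $x$ whose $6w$-neighborhood lies in $Q^\circ$ and has no flaw, let $d(x)$ be the largest second difference of the window means at $x$ and its neighbors. By Lemma \ref{second}, $d(x)$ is at most $Cw^{-2}$ times the sum of the gaps within bounded distance of the boundary of the window. So $d(x)\le Cb/(\la w)+d'(x)$, where $d'$ comes from long edges. Each long edge contributes to at most $Cw$ particles, so $\sum_xd'(x)\le Cb^4/w$.

Lay down a uniformly shifted square grid of mesh $r$, and keep the grid squares at distance at least $r$ from $\partial Q$. Their sides pass within $10w$ of a flaw with probability at most $Cb^4w/r=o(1)$. They pass within distance $2$ of a given particle with probability at most $C/r$. So we can fix a shift for which there is no flaw within $10w$ of the sides, and the sum of $d'$ over the particles within distance $2$ of the sides is at most $Cb^4/(rw)$.

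Follow the boundary of a grid square by a closed path $x_0,\dots,x_N=x_0$ of at most $Cr$ edges, which stays within distance $2$ of it and visits each particle a bounded number of times. Let $p\in\LL_j$ be the sum of the normals along the path. Let $A$ be the real linear map taking $e_1,e_2$ to the increments of the window mean at $x_0$ in these directions. It is within $C\sqrt\eps$ of the identity. Summing increments along the path gives
\[
0=\hat x_N-\hat x_0=Ap+O\Bigl(N\sum_td(x_t)\Bigr)=Ap+O\Bigl(\frac{r^2b}{\la w}+\frac{b^4}w\Bigr)=Ap+o(1).
\]
Therefore $p=0$.

It follows that labels are consistent on the $2$-neighborhood of the set formed by the grid lines and the grid squares with no flaw within distance $3$. Two points of this set are joined within it by a path of length comparable to their distance, so \eqref{bilip} holds. Its particles thus form one chart, with $|\partial\Lambda|\le C\ell+CrI/\la$. Cut the outer frame into $O(\ell/r)$ rectangles with sides at most $2r$, and use those without nearby flaws as further charts. At most $Cr^2I/\la\le CI/b$ particles remain.
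\end{proof}

\subsection{Counting}

\begin{lemma}\label{count}
If $\ell(Q)\le\la b$ and $t(X)$ is the least cost of an atlas in $Q$, then
\[
\int_{\mathrm{packings}}\exp\bigl(-G(Q)-t(X)\log^3\la\bigr)\,d\mathfrak m_Q\le2.
\]
\end{lemma}
\begin{proof}
Center $Q$ at the origin. We may split charts into connected ones without raising the cost, and so assume that each $\Lambda$ is connected and contains $0$. Then $\Lambda$ lies in a disc of radius $C|Q|$ and is determined by $\partial\Lambda$. For an atlas of cost $t$ there are thus at most $\la^{Ct}$ choices for the types, the sets $\Lambda$, the long edges, and the number of uncharted particles.

Fix these data and integrate over positions. Each uncharted particle contributes at most $\la^C$. Write the particle labelled $p$ as $p+\varphi(p)/\la$, so that $|\varphi(p)|\le\la^4$. A chart contributes at most $e^{-\Phi_\la|\Lambda|}$ times the integral \eqref{Psi} with weights \eqref{W}, with $h=0$, and with the long edges omitted. By Lemma \ref{shape}(a),(b), the product of all contributions is at most $\exp(Ct\log^2\la)$. Now sum over $t$.
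\end{proof}

Let $\ell=\ell(Q)\ge\la$. Cut $Q$ into the fewest equal squares of side at most $\la b$. Then \eqref{jensen} and Lemmas \ref{atlas} and \ref{count} give
\begin{equation}\label{ent}
H(X_Q)\le\E G(Q)+C\log^3\la\,\Bigl(\frac{|Q|}{\min\{\ell,\la b\}}+\frac{\E I(Q)}b\Bigr).
\end{equation}
All but $Cf(Q^\circ)+C\ell$ edges of $\cT(Q)$ lie in two of its triangles. So Lemma \ref{energy} and \eqref{tri} give
\begin{equation}\label{en}
P\cE(Q)\ge G(Q)+\tfrac12G'(Q)+c\la f(Q^\circ)-Cb\ell+\frac{3\la}4\sum_{\cT(Q)}\bigl(|\alpha|^2-|\beta|^2\bigr).
\end{equation}
We have $\la\sum|\beta|^2\le Cb^2|Q|/\la+C\eps G'(Q)$. Hence
\begin{align}
P\cE(Q)&\ge G(Q)+cI(Q)-Cb^2|Q|/\la,\label{crude1}\\
F(Q)&\ge c\,\E I(Q)-\gamma\,\E N(Q)-Cb^2|Q|/\la.\label{crude2}
\end{align}

For a clean particle $x$, let $a_i(x)$ be $(2w+1)^{-2}$ times the sum of $\la g_e$ over the edges of direction $i$ in its window.

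\begin{lemma}\label{conc}
If $\ell(Q)\ge\la^2$ and $F(Q)\le|Q|/\la$, then $\E I(Q)\le Cb^2|Q|/\la$ and
\[
\E\sum_{x\in X_Q\ \mathrm{clean}}|a(x)-a^*|^2=o(|Q|).
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{crude2} and Lemma \ref{gamma}. For the second, fix $\delta>0$. By Theorem \ref{smooth} and concavity, there is $\theta\in(0,\frac12)$ such that
\[
\Phi(a)+\theta|a-a^*|\le\Phi^*+\theta\delta/2\qquad\text{for all }a.
\]
Put $u(x)=\theta(|a(x)-a^*|-\delta)_+$ and $m=2w+1$. Consider the integral \eqref{Psi} on the window of $x$, with weights \eqref{W} and $h=0$, and insert the factor
\[
e^{m^2u(x)}\le1+\sum_{\omega\in\{\pm1\}^3}\exp\bigl(\theta m^2(\omega\cdot(a(x)-a^*)-\delta)\bigr).
\]
Apply Lemma \ref{shape}(a) to the first term, and (a),(d) with $\pi_i=1-\theta\omega_i$ to the others. Since $\Phi^*-\theta\delta/2\le\Phi_\la$ for large $\la$, the integral is still at most $\exp(m^2\Phi_\la+Cm\log^2\la)$.

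Cut $Q$ into equal squares $Q'$ with side in $[r,2r]$. If $I(Q')<b$, the particles at distance at least $30$ from $\partial Q'$ form one chart without long edges. In this case let $U$ be the sum of $u(x)$ over particles at distance at least $6w$ from $\partial Q'$. Otherwise use the empty atlas and put $U=0$. The expected proportion of squares of the second kind is at most $Cr^2b/\la$.

There are $m^2$ periodic tilings of the labels by translates of a window along the grid it generates. The function $U$ is the average, over these tilings, of $m^2\sum u(x)$ summed over the relevant centers of tiles. Use convexity of the exponential, drop the links between tiles, and apply Lemma \ref{shape}(a) to the remaining pieces. We find that inserting $e^U$ in the proof of Lemma \ref{count} multiplies the bound by at most $\exp(Cr^2w^{-1}\log^2\la)$. By \eqref{jensen}, summed over the squares $Q'$,
\[
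H(X_Q)\le\E G(Q)-\sum_{Q'}\E U+C|Q|w^{-1}\log^3\la.
\]
On the other hand, \eqref{crude1} and our hypothesis give $H(X_Q)\ge\E G(Q)-Cb^2|Q|/\la$. Thus $\sum\E U\le C|Q|w^{-1}\log^3\la$. The expected number of particles not counted in these sums is $O(|Q|b^{-5})$, and $|a(x)|\le3b$ for clean $x$. So the expectation in the lemma is at most $(C\delta^2+o(1))|Q|$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{fe}}]
The bound $F(Q)\ge-o(|Q|)$ follows from \eqref{crude2} and Lemma \ref{gamma}. Apply \eqref{crude2} to a stationary Gibbs measure, for which $F(Q)\le0$. It shows first that $\E f(Q^\circ)=o(|Q|)$, so that $\E N(Q)\ge c|Q|$, and then that $\gamma\ge-Cb^2/\la$. Hence $\gamma=o(1)$.

For the last claim we may assume $F(Q)\le|Q|/\la$. Move to $\hat x$ only those clean particles $x\in Q$ that are at distance at least $10w$ from $\partial Q$. We keep the notation $\hat\alpha,\hat\beta,Y$, whose meaning is unchanged on $\frac12Q$. Moving a vertex surrounded by six triangles changes neither their total signed area nor the sum of the six gaps at that vertex. By \eqref{tri}, the last sum in \eqref{en} therefore equals
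\begin{equation}\label{quad}
\sum_{\cT(Q)}\bigl(|\hat\alpha|^2-|\hat\beta|^2\bigr)\ \ge\ \alpha_0^2|\cT(Q)|+\sum_{\cT(Q)}Y-2\sum_{\cT(Q)}\bigl(|\hat\beta|^2+\alpha_0|\mathrm{Re}\,\hat\alpha-\alpha_0|\bigr).
\end{equation}

We bound the final sum by the second part of \eqref{tri}, in three cases. If all three vertices were moved, the new gaps are $(a_i(x)+O(b/w))/\la$, where $x$ is a vertex. By Lemma \ref{conc}, these triangles contribute $o(|Q|/\la^2)$ in expectation. A triangle with a long side was not moved, and these triangles contribute at most $C\eps G'(Q)/\la$. For every other triangle the new gaps are $O(b^{11}/\la)$, by Lemma \ref{second}. The expected number of such triangles is at most $Cw^2\E I(Q)/b+Cw\ell(Q)\le Cb^{11}|Q|/\la$, so they contribute $O(b^{33}|Q|/\la^3)=o(|Q|/\la^2)$.

Finally $|\cT(Q)|\ge2N(Q)-Cf(Q^\circ)-C\ell(Q)$, and $\frac{3\la}4\cdot2\alpha_0^2=\frac2{3\la}$. Substituting \eqref{quad} in \eqref{en} and subtracting \eqref{ent}, we obtain
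\[
F(Q)\ge\Bigl(\frac2{3\la}-\gamma\Bigr)\E N(Q)+c\,\E I(Q)+c\la\,\E\sum_{\cT(Q)}Y-o(|Q|/\la).
\]
Lemma \ref{gamma} finishes the proof.
\end{proof}

\section{Seams}\label{seams}

Two crystals of the same type generally differ by a translation. Separating them by an empty strip costs of order $\la$ per unit length. In this section we join them for an arbitrarily small multiple of that price.

Fix a small $\eta>0$. From now on $o(\cdot)$ may depend on $\eta$, but $c$ and $C$ do not. A \textit{block} is a square of side $L=M\la$, where $M=M(\eta)\ge1$ is chosen in Theorem \ref{seam}.

\begin{definition}
A block $B$ is \textit{good of type $j$} if its $20$-neighborhood is covered by tight triangles of type $j$ and there is a translate of $(1+\alpha_0)\LL_j$ with the following property. Within distance $10$ of $\partial B$, every particle is within $\eta$ of a point of the translate, and every point of the translate is within $\eta$ of a particle.
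\end{definition}

\begin{lemma}\label{good}
If $\ell(Q)\ge2L$, the points of $Q$ that are not centers of good blocks have total area at most $C\eta^{-2}L^2\cD(2Q)$.
\end{lemma}
\begin{proof}
Blocks within distance $20$ of a flaw account for area at most $CL^2f(2Q)$. In any other block $B$, move the clean particles to their window means, which displaces them by $o(1)$. Position minus $(1+\alpha_0)\sigma$ then changes by at most $2\sqrt{Y_\Delta}$ along a side of $\Delta$. So $B$ is good unless $\sum\sqrt{Y_\Delta}\ge c\eta$, summed over the $O(L)$ triangles within distance $15$ of $\partial B$. In that case $\sum Y_\Delta\ge c\eta^2/L$. A given triangle enters this sum for a set of centers of area $O(L)$, and the lemma follows.
\end{proof}

Let $U$ be a union of $u$ blocks of a square grid, let $X$ be a packing in its complement, and fix a type $j$. A side separating $U$ from an outer block $B$ is \textit{matched} if $X$ agrees on $B$ with some packing for which $B$ is good of type $j$. Let $u'$ be the number of unmatched sides on $\partial U$, and let $U^+$ be the $2$-neighborhood of $U$.

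\begin{theorem}\label{seam}
There is $M$ such that, for large $z$, one can always find a random finite set $X'\subset U$ for which $X\cup X'$ is a packing whose energy satisfies
\[
\E\bigl[P\cE(U^+)-\gamma|X'|\bigr]-H(X')\le C\la L(\eta u+u').
\]
\end{theorem}
\begin{proof}
Assign to every side of every block of $U$ a translate $\theta+(1+\alpha_0)\LL_j$ with $|\theta|\le2$. For a matched side take the translate in the definition of a good block, and otherwise take $\theta=0$. By our choice of axes there is $C_1$ such that $C_1|\langle\nu,\mathbf n\rangle|\ge2$ for all normals $\nu$ and all unit vectors $\mathbf n$ along the axes.

We first fill a block $B\subset U$. Choose a smooth function $\Theta$ whose derivatives of order $i\le2$ are $O((\eta L)^{-i})$, as follows. For each side, with inward normal $\mathbf n$, it equals $\theta+C_1\eta\mathbf n$ within $\eta L/4$ of the part of that side more than $\eta L$ from the corners. For $p\in\LL_j$ put $y_p=(1+\alpha_0)p+\Theta((1+\alpha_0)p)$. Whenever $y_p$ lies in $B$ at distance more than $\eta$ from $\partial B$, we place a particle at $y_p+\varphi(p)/\la$. The gap along a link $e=(p,p+e_i)$ is then $(a_i(p)+D_e\varphi)/\la$, where $a(p)=a^*+O(1/(\eta M))$ and $a(p)$ varies by $o(1)$ over bounded distances. By Theorem \ref{smooth} we can choose $M$ so that
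\[
\Phi^*-\Phi(a(p))\le\eta/M.
\]

Choose $\varphi$ uniformly by the filling construction. We use only rhombi at distance at least $10$ from $\partial B$, each with parameter $a(p)-3\delta$ for one of its sites $p$. Take $\delta$ small and then $m$ large, independently of $z$, so that the logarithm of the volume per site is within $\eta/M$ of $s(a(p))$. This gives a packing in $B$ of entropy at least
\[
\sum_p\bigl(s(a(p))-\Phi_\la-\eta/M\bigr)-o(L^2).
\]
By Lemma \ref{energy} and \eqref{tri}, $P$ times its energy at distance more than $10$ from $\partial B$ is at most $\sum_p|a(p)|+o(L^2)$, since the terms $D_e\varphi$ telescope. As $\gamma\to0$ and $\Phi_\la\to\Phi^*$, the contribution so far is at most $C\eta L^2/M=C\eta\la L$. We fill the blocks independently.

It remains to treat the sides. Call a point $y$ of a side \textit{unsound} in any of three cases: the side is unmatched; $y$ is within $\eta L$ of a corner; or some point of the translate assigned to the side lies within $10$ of $y$ and within $(C_1+2)\eta$ of the line of the side. The axes are irrational directions for $\LL_j$. By equidistribution on segments of a large fixed length, and since $\alpha_0\to0$, each side has at most $C\eta L$ lattice points of the last kind. So the $20$-neighborhood of the unsound points meets the sides in total length at most $CL(\eta u+u')$. Omit every new particle whose site $y_p$ is within distance $2$ of an unsound point. This changes the preceding estimates by $o(L^2)$ per block.

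Near a sound point, the particles on both sides correspond bijectively to the points of one translate, before any omissions. If a link crosses the side into $B$ with normal $\nu$, then $\langle\nu,\mathbf n\rangle>0$, and its gap is at least $C_1\eta\langle\nu,\mathbf n\rangle-\eta-o(1)>0$. So no conflicting pair straddles a sound point, and after the omissions we have a packing. Within distance $10$ of the sides, the energy per unit length is at most $C\eta$ away from the $20$-neighborhood of the unsound points, because the packing is $C\eta$-close to a lattice there. Elsewhere it is at most $C$. Multiplying by $P$ completes the proof.
\end{proof}

\section{Patchworks}\label{patch}

We now prove Theorem \ref{precise}. Let $\mu$ be an ergodic Gibbs measure. Throughout this section the law of $X$ is the average of $\mu$ over the $6k$ rotations of $K$, which is again a stationary Gibbs measure.

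Let $D$ be the least multiple of $L$ exceeding $C_2\eta^{-3}L^2$, where $C_2$ is a large constant. Thus $D$ has order $\la^2$. Tile the plane by \textit{cells} of side $D$, and the cells by blocks. Let $Q_y$ be the square of side $D$ centered at $y$.

\begin{definition}
A point $y$ is \textit{bad} if $\cD(2Q_y)>\sqrt\eta\,D$. A \textit{contour} is a component of the open $10D$-neighborhood of the set of bad points. Given an integer $n\ge1$, a contour is \textit{large} if its diameter is at least $nD$, and \textit{small} otherwise. A \textit{wall} is a closed cell meeting a large contour. The \textit{hull} of a bounded contour is obtained by filling its holes.
\end{definition}

Let $\rho_n$ be the probability that a given cell is a wall, and let $q_n$ be the probability that the origin lies in the hull of a small contour. Following a ray from the origin gives
\begin{equation}\label{q}
q_n\le\sum_{1\le i<n}(i+2)\rho_i.
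\end{equation}
By Lemma \ref{var} and Theorem \ref{fe}, a square of side $O(D)$ has expected disorder $o(D)$. Hence $\rho_n\le\rho_1=o(1)$, and the origin is a flaw with probability $o(1)$.

Suppose that $y$ is not bad. The union of the tight triangles of any one type has perimeter at most $C\sqrt\eta D$ inside $Q_y$. By the isoperimetric inequality in a square, one type $j(y)$ covers all of $Q_y$ except for area $C\eta D^2$. By Lemma \ref{good} and the choice of $D$, all points of $Q_y$ outside a set of area $C\eta D^2$ are centers of good blocks of type $j(y)$. Two points that are not bad and are within $D/2$ of each other have the same value of $j(y)$.

We give every point $y$ outside the large contours a \textit{color}. If $y$ is in no hull of a small contour, its color is $j(y)$. Otherwise take the largest such hull containing $y$. Its boundary is connected and contains no bad point, so $j(\cdot)$ is constant there, and this value is the color of $y$. The color is locally constant. So cells that are not walls have a color, and two such cells that touch have the same color.

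\begin{lemma}\label{collar}
Suppose that $q_n\le\eta$, and let $B$ be a block in a cell $Q$.
\begin{enumerate}
\item[(a)] For each $j$, the probability $p_j$ that $Q$ has color $j$ is at least $1/(2k)$.
\item[(b)] The event that $Q$ has a color $j$ but $B$ is not good of type $j$ has probability at most $C\eta$.
\item[(c)] The probability that this event occurs and $Q$ touches a wall is at most $C\eta\rho_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the set of points $y$, at distance at least $2D$ from all bad points, that are not centers of good blocks of type $j(y)$. It fills a proportion at most $C\eta$ of every cell. By stationarity, the center $y$ of $B$ lies in $\mathcal N$ with probability at most $C\eta$. Outside a further event of probability $\rho_1+q_n$, the cell $Q$ meets no contour and has color $j(y)$. This proves (b). It also proves (a), since $y$ is equally likely to lie in a triangle of each type.

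If $Q$ has a color and touches a wall, then $y$ is within $3D$ of a boundary point $y_0$ of a large contour. The open disc of radius $10D$ about $y_0$ contains no bad point, so $j(\cdot)$ is constant on it. Also $y_0$ lies in no hull of a small contour, so the boundary of any such hull containing $y$ meets this disc. Hence $Q$ has color $j(y)$, and the event in (c) forces $y$ to lie in $\mathcal N$ within distance $3D$ of a large contour. This last event is defined without reference to the grid. Averaging over the position of $y$ in a cell bounds its probability by $C\eta\rho_n$.
\end{proof}

\begin{lemma}\label{peierls}
If $\eta$ is small and $z$ is large, then for every $n$ with $q_n\le\eta$ we have $\rho_n\le e^{-\la n}$.
\end{lemma}
\begin{proof}
Let $T$ be a square made of $t$ cells. We will let $t\to\infty$ with everything else fixed, and we omit terms whose ratio to $t$ tends to zero. Let $\Gamma$ record the set $W$ of walls in $T$, which walls contain a bad point, and the colors of the other cells. Let $R_j$ be the union of the cells of color $j$. We write $F(\cdot\mid\Gamma)$ for the free energy of the conditional law given $\Gamma$, averaged over $\Gamma$. By Lemma \ref{var},
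\begin{equation}\label{split}
0\ge F(T)\ge F(W\mid\Gamma)+\sum_jF(R_j\mid\Gamma)-H(\Gamma),
\end{equation}
where $H(\Gamma)$ is Shannon entropy. We estimate the three terms in turn.

\smallskip\noindent\textit{The walls.}
Every wall is within $10D$ of a wall $Q$ containing a bad point. For such a $Q$, the square $7Q$ consists of walls, and $\cD(\frac72Q)>\sqrt\eta D$. Using only $\Gamma$, choose a maximal disjoint family of these squares in $T$. Its expected size is at least $c\rho_nt$. Apply Theorem \ref{fe} to the conditional law in each of these squares and in each remaining wall. Since $D^2/\la$ is at least $\la D$ and is of the same order,
\begin{equation}\label{walls}
F(W\mid\Gamma)\ge(c\sqrt\eta-o(1))\,\la D\rho_nt.
\end{equation}

\smallskip\noindent\textit{The colored regions.}
Fix $j$, and take independent copies $(X^i,\Gamma^i)$, $i\ge1$. The \textit{index} of a cell is the least $i$ for which it has color $j$ in $X^i$. Let $A^i$ be the union of the cells of index $i$ in $T$. Write $F^i$ for the free energy of $X^i$ conditional on all the $\Gamma^{i'}$, averaged over these variables.

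Order the cells. By the chain rule, $F(R_j\mid\Gamma)=\E\sum_{Q\subset R_j}F_Q(\Gamma)$, where $F_Q$ is computed with the entropy of $X_Q$ conditional on the earlier cells of $R_j$. Conditioning on fewer cells can only increase entropy. A cell is unused by the first $i-1$ samples with probability $(1-p_j)^{i-1}$, independently of $X^i$. Therefore
\begin{equation}\label{shearer}
\sum_iF^i(A^i)\le\sum_i(1-p_j)^{i-1}F(R_j\mid\Gamma)=\frac{F(R_j\mid\Gamma)}{p_j}.
\end{equation}

Let $U$ be the union of the blocks in $T$ that touch cells of two different indices. The union of the sets $X^i\cap(A^i\setminus U)$ is a packing. Complete it by Theorem \ref{seam}, applied conditionally on all the samples. By Theorem \ref{fe}, each block that we removed had conditional free energy at least $-o(L^2)$. The energy outside $U^+$ is unchanged except near $\partial T$, and conditioning lowers entropy. So the new packing has free energy in $T$ at most
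\begin{equation}\label{new}
\sum_iF^i(A^i)+C\la L\,\E(\eta u+u').
\end{equation}

Let $Q$ and $Q'$ be touching cells. If $Q$ has the smaller index $i$, then $Q'$ is a wall in $X^i$. This has probability at most $\sum_i(1-p_j)^{i-1}\rho_n\le C\rho_n$, so $\E u\le C\rho_ntD/L$.

Apart from sides on $\partial T$, an unmatched side belongs to a block $B$ of some cell $Q$, where $B$ is within $2L$ of a cell $Q'$ of different index and is not good of type $j$ in the sample used on $Q$. Fix such $B$, $Q$ and $Q'$. The probability that this happens with $Q$ having the smaller index is at most $C\eta\rho_n/p_j$, by Lemma \ref{collar}(c). With probability at most $C\rho_n$ it is $Q'$ that has the smaller index. Given this, the sample used on $Q$ has the law of $X$ conditioned on $Q$ having color $j$, so $B$ fails to be good of type $j$ with probability at most $C\eta/p_j$, by Lemma \ref{collar}(b). Hence $\E u'\le C\eta\rho_ntD/L$.

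By Lemma \ref{var}, the quantity \eqref{new} is nonnegative up to omitted terms. With \eqref{shearer}, this gives
\begin{equation}\label{regions}
F(R_j\mid\Gamma)\ge-C\eta\,\la D\rho_nt.
\end{equation}

\smallskip\noindent\textit{The entropy of $\Gamma$.}
Every connected component of $W$ that does not touch $\partial T$ has at least $n/2$ cells. Mark one cell in each component. The expected number of marks is at most $2\rho_nt/n$. Given the marks, we can describe $\Gamma$ with a bounded number of bits per wall, by exploring each component and recording the colors next to it. Hence
\begin{equation}\label{code}
H(\Gamma)\le\rho_nt\Bigl(C+\frac2n\log\frac{en}{2\rho_n}\Bigr).
\end{equation}

For small $\eta$, the term $c\sqrt\eta$ in \eqref{walls} dominates the terms $C\eta$ in \eqref{regions}. So if $\rho_n>0$, then \eqref{split} and \eqref{code} give $\frac2n\log\frac{en}{2\rho_n}\ge c\sqrt\eta\,\la D$. Since $D\to\infty$, the lemma follows.
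\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{precise}}]
We have $q_1=0$. By \eqref{q} and Lemma \ref{peierls}, induction gives $q_n\le\eta$ and $\rho_n\le e^{-\la n}$ for all $n$, once $z$ is large. So almost surely every contour is bounded, and by the Borel--Cantelli lemma each point lies in only finitely many hulls.

We may therefore define colors with all contours regarded as small. The color is now defined and locally constant on the whole plane, so it takes a single value $J(X)$. This value is unchanged when $X$ is translated. As in the proof of Lemma \ref{collar}, the origin lies in a tight triangle of type $J$ with probability at least $1-C\eta$. The same holds under $\mu$, which is at most $6k$ times the law of $X$. Since $\mu$ is ergodic, $J$ is $\mu$-almost surely constant. As $\eta$ was arbitrarily small, the proof is complete.
\end{proof}

\section{Generalizations}\label{gen}

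Our proof used only three properties of the polygon $K$. Its sides are tangent to the unit circle, its set of normals is invariant under rotation by $60^\circ$, and its isometries permute the resulting lattices $\LL_j$ transitively. Moreover, the gas depends on a convex figure $S$ only through $S-S$, and an invertible linear map merely rescales the activity. The same proof therefore gives the following.

\begin{theorem}
Let $S$ be a convex figure such that $S-S$ is a linear image of a $6k$-gon with these three properties. For all sufficiently large $z$, the gas of translates of $S$ has at least $k$ ergodic Gibbs measures.
\end{theorem}

For instance, $S$ may be the intersection of any two distinct congruent regular hexagons with the same center. Here $k=2$, and the broken symmetry is a reflection.

The figures in Theorem \ref{main} approximate a disc arbitrarily well, but our threshold for $z$ depends on $n$. Flat sides are responsible for the term $|\alpha|^2$ in \eqref{tri} being a genuine cost, and this is what holds the orientation of the crystal in place. For discs the orientation varies continuously at no cost, and our argument does not apply.

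\end{document}
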